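# Sharp area bounds and a dimension-free gap for quasi-Einstein manifolds with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every real $m\ge1$ and in every dimension, the hemisphere has the largest total boundary area among compact $m$-quasi-Einstein manifolds with a given Einstein constant, and that it is the only maximizer. No assumption is made on the boundary. For $m>1$, every other solution falls short by a relative amount of at least $10^{-8}$, independently of $m$ and of the dimension. The same method gives a dimension-free volume gap for positive Einstein manifolds.

## 1. Introduction

Let $(M^n,g)$, $n\ge2$, be compact and connected, with nonempty boundary and interior $M^\circ$. It is *$m$-quasi-Einstein* if there is a function $u$, smooth up to the boundary, such that

$$\nabla^2u=\frac um(\mathrm{Ric}-\lambda g),\qquad u>0\text{ in }M^\circ,\qquad u=0\text{ on }\partial M .$$

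We allow any real $m\geq1$. In the *static* case $m=1$ one also requires $\Delta u=-\lambda u$.

By [HPW, Propositions 2.2 and 2.3, Theorem 4.1], we have $\lambda>0$, the boundary is totally geodesic, and $|\nabla u|$ equals a positive constant $\kappa_i$ on each boundary component $\Sigma_i$. We scale $g$ and $u$ so that

$$\lambda=d-1,\quad\text{where } d=n+m,\qquad\text{and}\qquad \max_i\kappa_i=1 .$$

The model is the unit hemisphere $\mathbb S^n_+$ with its height function $u_0$. Put $\omega_k=|\mathbb S^k|$ and

$$V_p=\int_Mu^p\,dV\Big/\int_{\mathbb S^n_+}u_0^p\,dV .$$

### Previous results

**The case $m>1$.** Improving on [DG, FS], Diógenes, Gadelha and Ribeiro [DGR, Theorem 1] proved that $|\partial M|\le\omega_{n-1}$ if $M$ is oriented, $\partial M$ is connected, and either $\partial M$ is Einstein or $n=3$. In the equality case they showed that $\partial M$ is round, and they asked whether the interior is rigid too.

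Diógenes, Gonçalves and Ribeiro [DGoR] refined this bound using the first Jacobi eigenvalue, still for connected Einstein boundary. For connected boundary they also proved

$$|\partial M|\le n(\lambda_1+1)^{-1/2}\,\mathrm{Vol}(M),\tag{1.1}$$

where $\lambda_1$ is the first Dirichlet eigenvalue. This improves [DGR, Corollary 1].

**The case $m=1$.** For $n=3$ and connected boundary, the area bound is due to Boucher, Gibbons and Horowitz [BGH]. When all the $\kappa_i$ are equal, it follows in every dimension from Bishop's theorem; see Gibbons, Hartnoll and Pope [GHP, §5.3]. Borghini and Mazzieri [BM] bound the areas of individual horizons in terms of a mass parameter. Solutions with many horizons and unequal $\kappa_i$ were constructed recently [Mc].

**Gap theorems.** A closed $d$-manifold with $\mathrm{Ric}=(d-1)g$ and volume greater than $(1-\varepsilon(d))\omega_d$ is round; see [An, HM]. Here $\varepsilon(d)$ comes from a compactness argument. A sharp volume gap is known in the Kähler category [LMZ].

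### New results

**Theorem A.** *Let $m>1$ and $n\ge2$. If $M$ is not the hemisphere, then*

$$\frac{|\partial M|}{\omega_{n-1}}\le V_m\le 1-10^{-8}.$$

*Without the normalization of $\lambda$: either $M$ is a round hemisphere, or*

$$|\partial M|\le(1-10^{-8})\Big(\frac{m+n-1}{\lambda}\Big)^{\frac{n-1}2}\omega_{n-1}.$$

Here $|\partial M|$ is the sum of the areas of all components. Theorem A removes the Einstein, connectedness and orientability hypotheses from [DGR, Theorem 1]. It answers the rigidity question, and it strengthens rigidity to a universal gap.

**Theorem B.** *If $m>1$, then*

$$|\partial M|\le \frac{2\omega_{n-1}}{\omega_n}\mathrm{Vol}(M),$$

*with equality only for the hemisphere. If $m\ge2$ and $M$ is not the hemisphere, then $\mathrm{Vol}(M)\le(1-10^{-8})\,\omega_n/2$.*

The first inequality is always stronger than (1.1). Indeed, $-\Delta u\le nu$ by §2, so $\lambda_1\le n$. Moreover, Cauchy–Schwarz for $u_0$ gives $2\omega_{n-1}/\omega_n<n/\sqrt{n+1}$.

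**Theorem C.** *Let $m=1$. If $M$ is not the hemisphere, then*

$$\sum_i\kappa_i|\Sigma_i|<\kappa_{\min}\,\omega_{n-1}\qquad\text{and}\qquad \sum_i\kappa_i|\Sigma_i|\le(1-10^{-8})\,\kappa_{\max}\,\omega_{n-1}.$$

*In particular $|\partial M|<\omega_{n-1}$, for any number of horizons and any surface gravities.*

**Theorem D.** *A closed connected manifold $N^d$, $d\geq 2$, with $\mathrm{Ric}=(d-1)g$ is either the unit sphere or satisfies $\mathrm{Vol}(N)\le(1-10^{-8})\,\omega_d$.*

To my knowledge, no gap independent of the dimension was previously known even in this last setting.

The following examples show the limits of these statements.

* We do not find the optimal gap in Theorem A. It is at most $1-2/e$, because the suitably scaled products $\mathbb S^{n-2}_+\times\mathbb S^2$ have $|\partial M|/\omega_{n-1}=\frac{2(n-2)}{d-1}\big(\frac{d-3}{d-1}\big)^{(n-3)/2}\to2/e$ as $n\to\infty$.
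* For $m=1$ and $n\ge 3$ there is no gap for the total area, as Schwarzschild–de Sitter metrics of small mass show.
* The area bound fails for small $m$. The cylinder $I\times\mathbb S^3$ with $m=1/10$ has $|\partial M|/\omega_3=2(20/31)^{3/2}>1$.

**Method.** A divergence identity bounds the area by the weighted volume $V_m$. To bound $V_m$, we rewrite a Bochner formula as an inequality for the Jacobi operator along a geodesic flow, where its constants no longer depend on the dimension. The maximal ergodic inequality then selects a point from which Bishop's comparison loses a definite amount.

## 2. Identities and a Bochner inequality

We use orthonormal frames and sum over repeated indices. Our conventions are $\mathrm{Ric}_{ik}=R_{ijkj}$ and $[\nabla_i,\nabla_j]\alpha_k=R_{ijkl}\alpha_l$. All norms are full tensor norms. Define smooth tensors on $M$ by

$$A=\frac{\mathrm{Ric}-(n-1)g}{m},\qquad B_{ijkl}=R_{ijkl}-g_{ik}g_{jl}+g_{il}g_{jk},\qquad C_{ijk}=\nabla_iA_{jk}-\nabla_jA_{ik}.$$

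On $M^\circ$ put

$$X=\frac{\nabla u}u,\qquad w=\frac{1-u^2-|\nabla u|^2}{u^2},\qquad D=AX+wX,$$

$$Y_{ijk}=B_{ijkl}X_l,\qquad Z_{ijk}=X_iA_{jk}-X_jA_{ik}.$$

The quasi-Einstein equation gives

$$\nabla^2u=u(A-g),\qquad \nabla_iX_j=A_{ij}-g_{ij}-X_iX_j,\qquad \nabla w=-2D.\tag{2.1}$$

The Ricci and Bianchi identities give

$$B_{ijkj}=mA_{ik},\qquad C=Y-Z,\qquad \nabla_lB_{ijkl}=-mC_{ijk},\qquad \operatorname{div}A=\tfrac12\nabla\operatorname{tr}A.\tag{2.2}$$

If $A\equiv0$, and in particular if $B\equiv0$, then $\nabla^2u=-ug$, $u>0$ in $M^\circ$ and $u|_{\partial M}=0$. By Reilly's version of Obata's theorem [Re], $M$ is then the hemisphere.

Tracing $C=Y-Z$ gives $\frac12\nabla\operatorname{tr}A=-(m-1)AX-(\operatorname{tr}A)X$. Hence $u^2(\operatorname{tr}A-(m-1)w)$ is constant; this is the conservation law of Kim and Kim [KK]. Its value on $\Sigma_i$ is $(m-1)(\kappa_i^2-1)$, and some $\kappa_i$ equals $1$. Therefore

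$$\operatorname{tr}A=(m-1)w,\qquad \Delta u=\big((m-1)w-n\big)u.\tag{2.3}$$

If $m>1$, it follows that every $\kappa_i$ equals $1$ and that $w$ is smooth on $M$. If $m=1$, all terms with a factor $m-1$ are understood to be zero.

Define smooth nonnegative functions on $M$ by

$$F=|B|^2+4m|A|^2+2m(m-1)w^2,$$

$$G=|\nabla B|^2+4m|\nabla A|^2+4m|C|^2+4m(m-1)|\nabla w|^2 .$$

For integer $m$ these are $|W|^2$ and $|\nabla W|^2$, where $W$ is the Weyl tensor of the Einstein manifold $M\times_u\mathbb S^m$. The next lemma extends the classical Bochner argument for $W$ to real $m$.

**Lemma 1.** *We have*

$$\int_M(G+2\lambda F)\,u^m dV\le6\int_MF^{3/2}\,u^m dV.\tag{2.4}$$

*If $m>1$, then also $w\ge0$.*

The last assertion is the scalar curvature bound of [HPW, Remark 5.1]. We include its proof.

*Proof.* Write $\delta_i=\nabla_i+mX_i$, $L=\delta_i\nabla_i$ and $\beta=B_{ijkl}A_{ik}A_{jl}$. By (2.1)–(2.3),

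$$\delta_lB_{ijkl}=mZ_{ijk},\qquad \delta_iA_{ik}=(AX)_k-(m-1)wX_k,\qquad \delta_iX_i=(m-1)(w+|X|^2)-n .$$

When $\delta$ is commuted past $\nabla$, the contracted index contributes the tensor $\mathrm{Ric}-m\nabla X=\lambda g+mX\otimes X$.

*The tensor $B$.* By the second Bianchi identity,

$$\begin{aligned}\tfrac12\langle B,LB\rangle&=B_{ijkl}\,\delta_p\nabla_lB_{ijkp}\\&=mB_{ijkl}\nabla_lZ_{ijk}+\lambda|B|^2+m|Y|^2\\&\quad+B_{ijkl}\big(R_{pliq}B_{qjkp}+R_{pljq}B_{iqkp}+R_{plkq}B_{ijqp}\big).\end{aligned}$$

Let $Q$ be the last line with $R$ replaced by $B$. Each of its three terms is the trace of a product of three $n^2\times n^2$ matrices of norm $|B|$, so $|Q|\le3|B|^3$. The constant curvature part of $R$ contributes

$$2\big(\tfrac12|B|^2-m^2|A|^2\big)-|B|^2=-2m^2|A|^2.$$

Also

$$B_{ijkl}\nabla_lZ_{ijk}=2B_{ijkl}\nabla_l(X_iA_{jk})=-2\beta+2m|A|^2-\langle Y,Z\rangle+\langle Y,C\rangle .$$

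Hence

$$\langle B,LB\rangle=2\lambda|B|^2+2Q-4m\beta+4m\langle Y,C\rangle.\tag{2.5}$$

*The tensor $A$.* We have $LA_{jk}=\delta_i\nabla_jA_{ik}+\delta_iY_{ijk}-\delta_iZ_{ijk}$. Commuting derivatives gives

$$A_{jk}\delta_i\nabla_jA_{ik}=A_{jk}\nabla_j\big(AX-(m-1)wX\big)_k+\lambda|A|^2+m|AX|^2-\beta+|A|^2-(\operatorname{tr}A)^2 .$$

Direct differentiation, together with $\frac12|Z|^2=|X|^2|A|^2-|AX|^2$, gives

$$\begin{aligned}
A_{jk}\nabla_j(AX)_k&=\tfrac12\nabla_X|A|^2-\tfrac12\langle Z,C\rangle+\operatorname{tr}A^3-|A|^2-|AX|^2,\\
A_{jk}\nabla_j(wX_k)&=-2\langle AX,D\rangle+w\big(|A|^2-\operatorname{tr}A-A(X,X)\big),\\
A_{jk}\delta_iY_{ijk}&=\tfrac m2|Z|^2-\beta+m|A|^2-\tfrac12\langle Y,Z\rangle,\\
A_{jk}\delta_iZ_{ijk}&=\tfrac12\nabla_X|A|^2-\operatorname{tr}A^3-(n-1)|A|^2+(m-1)\big(w|A|^2+\tfrac12|Z|^2+\langle AX,D\rangle\big).
\end{aligned}$$

Combining these,

$$\langle A,LA\rangle=2\lambda|A|^2-2\beta+2\operatorname{tr}A^3-2(m-1)w|A|^2-\langle Z,C\rangle+2(m-1)\langle AX,D\rangle.\tag{2.6}$$

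*The function $w$.* Expanding $Lw=-2\delta_i(A_{ij}X_j+wX_i)$ gives

$$Lw=2\lambda w-2|A|^2-2(m-1)w^2+4\langle X,D\rangle.\tag{2.7}$$

In particular $\operatorname{div}(u^{m+2}\nabla w)\le2\lambda u^{m+2}w$. If $m>1$, multiply by $w_-=\max(-w,0)$ and integrate. This gives $\int u^{m+2}(|\nabla w_-|^2+2\lambda w_-^2)\le0$, so $w\ge0$.

*Conclusion.* Equations (2.5)–(2.7), with $Y-Z=C$ and $AX+wX=-\frac12\nabla w$, yield

$$\tfrac12LF=G+2\lambda F+\Big[2Q-12m\beta+8m\operatorname{tr}A^3-12m(m-1)w|A|^2-4m(m-1)^2w^3\Big].$$

Set $x=|B|$, $y=2\sqrt m\,|A|$ and $z=\sqrt{2m(m-1)}\,|w|$. Then $F=x^2+y^2+z^2$ and $(m-1)|w|\le z$. The bracket is therefore bounded in absolute value by

$$6x^3+y^2(3x+y+3z)+2z^3\le6F^{3/2}.$$

Since $\int_M(LF)u^m dV=0$, inequality (2.4) follows. ∎

## 3. From area to volume

We shall use the warped product

$$P=M^\circ\times\mathbb R,\qquad \hat g=g+u^2d\theta^2,$$

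and the function $\hat u=u\sin\theta$ on it.

**Proposition 2.** *If $m>1$ and $0\le p\le m$, then $|\partial M|/\omega_{n-1}\le V_p$. For $p=0$, equality holds only for the hemisphere. If $m\ge2$, then $V_0\le V_m$.*

*Proof.* For $k\ge2$ and $p\ge0$ let

$$\phi(z)=\phi_{k,p}(z)=\int_0^1(1-t^2+t^2z^2)^{\frac{p-1}2}\,t^{k-1}dt .$$

This function is positive, continuous for $z\geq0$, and smooth for $z>0$. Integrating the $t$-derivative of $t^k(1-t^2+t^2z^2)^{(p-1)/2}$ over $[0,1]$ gives

$$(1-z^2)\phi'-kz\phi=-z^p .$$

Differentiating under the integral sign gives $z\phi'\le\max(p-1,0)\,\phi$.

Suppose that a positive function $f$ on a Riemannian manifold satisfies

$$|\nabla f|^2=1-f^2-wf^2,\qquad \Delta f=\big((\ell-1)w-k\big)f,\tag{3.1}$$

where $w\ge0$ and $\ell\ge\max(1,p)$. Then

$$\operatorname{div}(\phi(f)\nabla f)=-f^p+wf\big((\ell-1)\phi(f)-f\phi'(f)\big)\ge-f^p.\tag{3.2}$$

First take $f=u$, $k=n$ and $\ell=m$. Integrate (3.2) over $\{u\ge\eta\}$ and let $\eta\to0$. Since $|\nabla u|=1$ on all of $\partial M$, we get

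$$\phi_{n,p}(0)\,|\partial M|\le\int_Mu^p\,dV .$$

On the hemisphere $w=0$, so equality holds there. Dividing by that equality proves the first claim.

For $p=0$ the coefficient of $w$ in (3.2) is strictly positive, so equality forces $w\equiv0$. Then $A\equiv0$ by (2.7), and $M$ is the hemisphere.

Now let $m\ge2$. On $M^\circ\times(0,\pi)\subset P$ we have

$$|\hat\nabla\hat u|^2=|\nabla u|^2\sin^2\theta+\cos^2\theta,\qquad \hat\Delta\hat u=\Big(\Delta u+\frac{|\nabla u|^2-1}{u}\Big)\sin\theta .$$

Thus $\hat u$ satisfies (3.1) with $k=n+1$, $\ell=m-1$ and the same $w$. Take $p=m-1$ and integrate (3.2) over $\{u\ge\eta\}\times[\eta,\pi-\eta]$. The flux through $\{u=\eta\}$ is $O(\eta)$. The outward flux through each of the other two faces tends to $-\phi(0)\mathrm{Vol}(M)$. Hence

$$2\phi_{n+1,m-1}(0)\,\mathrm{Vol}(M)\le\int_0^\pi\sin^{m-1}\theta\,d\theta\int_Mu^m\,dV .$$

Again equality holds on the hemisphere, so $V_0\le V_m$. ∎

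## 4. A quantitative Bishop lemma

Let $\gamma$ be a unit speed geodesic on $[0,\tau)$ in a $(k+1)$-manifold, with no point conjugate to $\gamma(0)$. In a parallel frame of $\gamma'^\perp$, write its Jacobi operator as $I+K(t)$. Let $J(t)\sim t^k$ be the volume density in polar coordinates.

Let $\mu\ge0$, and suppose that functions $f$ and $a$ satisfy

$$f''+(1+a)f=0,\quad f(0)=0,\quad f'(0)=1,\quad f>0\text{ on }(0,\tau),\qquad \operatorname{tr}K+\mu a=0 .$$

Put

$$\mathbf R=(K,a),\qquad|\mathbf R|^2=|K|^2+\mu a^2,\qquad\Theta=\frac{Jf^\mu}{\sin^{k+\mu}t}.$$

We use the corresponding inner product on all such pairs. When $\mu=0$, we omit $f$, $a$ and all second entries.

**Lemma 3.**

1. *We have $\tau\le\pi$, and $\Theta$ is nonincreasing with $\Theta(0^+)=1$. If $\Theta\equiv1$, then every normal Jacobi field vanishing at $0$ is $\sin t$ times a parallel field.*

2. *Let $0<T\le\frac15$ with $2T<\tau$, and let $0<h\le T^{-2}$. Suppose that*
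$$h+\int_0^T|\mathbf R'|\,dt\le|\mathbf R(0)|,$$
*and, if $\mu>0$, that $a(0)\ge-|K(0)|$. Then $\Theta(t)\le1-h^2T^4/81$ for $2T\le t<\tau$.*

*Proof.* Let $S$ be the shape operator of the geodesic spheres, so that $S'+S^2+I+K=0$. For $t<\min(\tau,\pi)$ put

$$\mathbf U=\big(S-(\cot t)I,\ f'/f-\cot t\big).$$

Then $\mathbf U=O(t)$ as $t\to0$. Squaring each entry of the pair separately, we have

$$(\sin^2t\;\mathbf U)'=-\sin^2t\;(\mathbf U^2+\mathbf R).\tag{4.1}$$

Pairing with $(I,1)$ and integrating gives

$$(\log\Theta)'=-\frac{E(t)}{\sin^2t},\qquad E(t)=\int_0^t\sin^2r\,|\mathbf U(r)|^2dr.\tag{4.2}$$

Thus $0<Jf^\mu\le\sin^{k+\mu}t$, which forces $\tau\le\pi$. If $\Theta\equiv1$, then $\mathbf U\equiv0$. This proves (1).

For (2), let $\mathbf e=\mathbf R(0)/|\mathbf R(0)|$. Then $\langle\mathbf R(t),\mathbf e\rangle\ge h$ on $[0,T]$. The first entry of $\mathbf e$ is at least $-I$, and by hypothesis the second is at least $-1$. Hence $-\langle\mathbf U^2,\mathbf e\rangle\le|\mathbf U|^2$.

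Pair (4.1) with $\mathbf e$ and integrate. Since $\int_0^t\sin^2r\,dr\ge t^3/3-t^5/15\ge0.33\,t^3$ for $t\le\frac15$, we obtain

$$0.33\,ht^3\le\sin^2t\,|\mathbf U|+E\le t\sqrt{E'}+E\qquad(0<t\le T).$$

Suppose that $E<h^2t^5/60$ at some such $t$. Then $E<ht^3/60$, because $ht^2\le1$, and so

$$E'\ge\big(0.33-\tfrac1{60}\big)^2h^2t^4>\tfrac1{12}h^2t^4 .$$

Thus $E-h^2t^5/60$ vanishes at $0$ and is increasing wherever it is negative. It is therefore nonnegative on $[0,T]$. Since $E$ is nondecreasing, (4.2) gives

$$-\log\Theta(2T)\ge\int_0^{2T}\frac{E}{t^2}\,dt\ge h^2T^4\Big(\frac1{240}+\frac1{120}\Big)=\frac{h^2T^4}{80}.$$

Finally, $e^{-z/80}\le1-z/81$ for $0\le z\le1$. ∎

We also need a standard fact about shortest paths. Since $\partial M$ is totally geodesic, the double of $M$ has a $C^2$ metric. Shortest paths in $M$ are therefore geodesics, and a geodesic tangent to $\partial M$ stays in $\partial M$. So a shortest path from $z\in\partial M$ to an interior point is transverse to $\partial M$ at $z$, and otherwise lies in $M^\circ$.

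## 5. The gap

**Proposition 4.** *Let $m\ge1$. If $M$ is not the hemisphere, then $V_m\le1-10^{-8}$.*

The proof occupies this section.

### 5.1. Polar coordinates on $P$

The manifold $P$ is incomplete, but it has enough minimizing geodesics.

**Lemma 5.** *If $x,y\in M^\circ$ and $0<\theta_1<\pi$, then $(x,0)$ and $(y,\theta_1)$ are joined by a minimizing geodesic in $P$.*

*Proof.* Choose $z\in\partial M$ minimizing $\operatorname{dist}(x,z)+\operatorname{dist}(z,y)$, and call the minimum $\rho$. Consider the curves in $P$ that join the two points and have length at most a fixed $\rho'<\rho$. Their projections to $M$ stay a definite distance from $\partial M$, so the curves lie in a compact subset of $P$. It therefore suffices to find one joining curve of length less than $\rho$.

Take Fermi coordinates $(r,\zeta)$ centered at $z$, and let $\kappa=|\nabla u|(z)\le1$. Where $r+|\zeta|=O(\eta)$, the metric $\hat g$ is within a factor $1+O(\eta)$ of the flat metric

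$$dr^2+\kappa^2r^2d\theta^2+|d\zeta|^2 .$$

For this flat metric, $\{r>0,\ 0\le\theta\le\theta_1\}$ is a convex wedge of angle $\kappa\theta_1<\pi$ with its edge removed.

Place shortest paths from $z$ to $x$ and from $z$ to $y$ in the slices $\theta=0$ and $\theta=\theta_1$. Their initial unit vectors $v_1,v_2$ lie in the two faces of the wedge and not in its edge. Hence $|v_1-v_2|<2$. Replace the initial pieces of length $\eta$ by the straight segment between their endpoints. The resulting curve lies in $P$ and has length

$$\rho-(2-|v_1-v_2|)\eta+O(\eta^2),$$

which is less than $\rho$ for small $\eta$. ∎

Let $e_0=u^{-1}\partial_\theta$. Then $\hat\nabla_{e_0}e_0=-X$, and $\hat\nabla_{e_0}\xi=\langle X,\xi\rangle e_0$ for vector fields $\xi$ on $M$. Write unit vectors of $P$ as $v=\xi+se_0$. The geodesic equations are

$$\nabla_t\xi=s^2X,\qquad s'=-s\langle X,\xi\rangle,\qquad \theta'=s/u .$$

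In particular $us$ is conserved.

Let $\mathcal S$ be the space of unit vectors with $s>0$, modulo translations in $\theta$. Along each orbit $u\ge us>0$, so the geodesic flow $\varphi_t$ on $\mathcal S$ is complete.

Let $\sigma$ be the probability measure on the half-sphere $\{|v|=1,\ s>0\}$ with density proportional to $s^{m-1}$. The finite measure

$$d\nu=u^m\,dV\,d\sigma$$

on $\mathcal S$ is a constant multiple of $(us)^{m-1}$ times the Liouville measure. Hence $\nu$ is invariant under $\varphi_t$.

Define $\hat B$ on $P$ in the same way as $B$ on $M$. The warped product formulas give

$$\hat B_{ijkl}=B_{ijkl},\qquad\hat B_{ijk0}=0,\qquad\hat B_{i0j0}=-A_{ij}.$$

So the form $K=\hat B(\cdot,v,\cdot,v)$, which annihilates $v$, has entries

$$K_{ij}=B_{ikjl}\xi_k\xi_l-s^2A_{ij},\qquad K_{i0}=s(A\xi)_i,\qquad K_{00}=-A(\xi,\xi).\tag{5.1}$$

Put

$$a=-A(\xi,\xi)+ws^2,\qquad\mu=m-1,\qquad\mathbf R(v)=(K,a).$$

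Then $\operatorname{tr}K+\mu a=0$ by (2.2) and (2.3). If $m>1$, then $a\ge K_{00}\ge-|K|$, because $w\ge0$.

Along a geodesic $u^2\theta'$ is constant, so

$$\hat u''=(u''-u\theta'^2)\sin\theta=\Big(A(\xi,\xi)-|\xi|^2+s^2\frac{|\nabla u|^2-1}{u^2}\Big)\hat u=-(1+a)\hat u .$$

Fix $x\in M^\circ$. For a unit vector $v$ at $(x,0)$ with $s>0$, let $\tau(v)$ be the supremum of the times up to which $\gamma_v$ is minimizing and $\theta<\pi$. The setting of Lemma 3 holds with $k=n$, $\mu=m-1$ and $f=\hat u(\gamma_v)/s(0)$. Extend the resulting function $\Theta_v(t)$ by zero for $t\geq\tau(v)$.

Integrate $\hat u^{m-1}$ over $M^\circ\times(0,\pi)$ in polar coordinates centered at $(x,0)$. By Lemma 5,

$$\int_0^\pi\sin^{m-1}\theta\,d\theta\int_Mu^m\,dV\le\int_{\{s>0\}}s^{m-1}\int_0^\pi\Theta_v(t)\sin^{d-1}t\,dt\,dv .$$

For the model, $M^\circ\times(0,\pi)$ is an open hemisphere of $\mathbb S^{n+1}$, and equality holds with $\Theta\equiv1$. Dividing by the model equality gives, for every base point $x$,

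$$V_m\le\frac{\int\!\int_0^\pi\Theta_v(t)\sin^{d-1}t\,dt\,d\sigma(v)}{\int_0^\pi\sin^{d-1}t\,dt}.\tag{5.2}$$

### 5.2. Averages of the Jacobi operator

Let $\mathbf R'(v)$ be the covariant derivative of $\mathbf R$ along $\gamma_v$ at $t=0$. Define $q\ge0$ on $M^\circ$ by $q^2=\int|\mathbf R|^2d\sigma$. The next lemma is a weighted version of spherical averages that are classical in the study of small geodesic balls [GV].

**Lemma 6.** *At every point of $M^\circ$,*

$$q^2=\frac{3F}{2d(d+2)},\qquad\int|\mathbf R|^4d\sigma\le24\,q^4,\qquad\int|\mathbf R'|^2d\sigma\le\frac{6\,G}{d(d+2)(d+4)} .$$

*Proof.* Extend $\mathbf R$ and $\mathbf R'$ homogeneously in $v$, with degrees $2$ and $3$. Let $\xi$ be a standard Gaussian vector in $\mathbb R^n$. Let $s>0$ be independent of $\xi$, with $s^2$ chi-square distributed with $m$ degrees of freedom. Thus $s^2$ has mean $m$ and variance $2m$.

The direction $v/|v|$ has law $\sigma$ and is independent of $|v|$. Moreover

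$$\mathbb E|v|^4=d(d+2),\qquad\mathbb E|v|^6=d(d+2)(d+4),\qquad\mathbb E|v|^8\ge(\mathbb E|v|^4)^2 .$$

It therefore suffices to prove

$$\mathbb E|\mathbf R|^2=\tfrac32F,\qquad\mathbb E|\mathbf R|^4\le24(\mathbb E|\mathbf R|^2)^2,\qquad\mathbb E|\mathbf R'|^2\le6G .$$

*Second moment.* We have $\mathbb EK_{ij}=0$ and $B_{ikjl}(B_{ikjl}+B_{iljk})=\frac32|B|^2$. Hence (5.1) gives

$$\mathbb E\sum_{i,j}K_{ij}^2=\tfrac32|B|^2+2m|A|^2,\qquad 2\,\mathbb E\sum_iK_{i0}^2=2m|A|^2,$$

$$\mathbb EK_{00}^2=2|A|^2+(m-1)^2w^2,\qquad\mathbb Ea^2=2|A|^2+(2m+1)w^2 .$$

Adding these, with weight $m-1$ on the last, gives $\frac32F$.

*Fourth moment.* Let $\psi$ be one of $K_{ij}$, $K_{00}$, $a$. Diagonalizing the quadratic form in $\xi$ writes $\psi$ as a linear combination of independent chi-square variables, with coefficients $c_j$ and degrees of freedom $n_j\ge1$. Its variance is $2\sum c_j^2n_j$, and its fourth cumulant is

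$$48\sum c_j^4n_j\le12(\operatorname{Var}\psi)^2 .$$

Hence $\|\psi\|_4\le|\mathbb E\psi|+15^{1/4}(\operatorname{Var}\psi)^{1/2}$, and so

$$\mathbb E\psi^4\le(1+\sqrt{15})^2(\mathbb E\psi^2)^2\le24(\mathbb E\psi^2)^2 .$$

For $\psi=K_{i0}$ the same inequality holds with the constant $3(1+2/m)\le9$. Expanding $|\mathbf R|^4$ and applying Cauchy–Schwarz to each term proves the claim.

*The derivative.* Components of $\hat\nabla\hat B$ with an odd number of zero indices vanish, because $\theta\mapsto-\theta$ is an isometry. Up to symmetries, the remaining ones are

$$\hat\nabla_p\hat B_{ijkl}=\nabla_pB_{ijkl},\qquad\hat\nabla_p\hat B_{i0j0}=-\nabla_pA_{ij},\qquad\hat\nabla_0\hat B_{ijk0}=Y_{ijk}-Z_{ijk}=C_{ijk}.$$

Put $H_{ijk}=C_{ikj}+C_{jki}-\nabla_kA_{ij}$. Then

$$\begin{aligned}
K'_{ij}&=\nabla_pB_{ikjl}\,\xi_p\xi_k\xi_l+s^2H_{ijk}\xi_k, &\qquad K'_{i0}&=s(\nabla_kA_{il}-C_{ikl})\xi_k\xi_l,\\
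K'_{00}&=-\nabla_pA_{kl}\,\xi_p\xi_k\xi_l, & a'&=K'_{00}+2s^2\langle\nabla w,\xi\rangle .
\end{aligned}$$

The last formula follows from the geodesic equations and $\nabla w=-2D$.

A Gaussian cubic form $T_{pkl}\xi_p\xi_k\xi_l$ is the sum of its linear part $(T_{jkk}+T_{kjk}+T_{kkj})\xi_j$ and a Hermite polynomial of degree three. The latter is orthogonal to linear functions of $\xi$ and has second moment at most $6|T|^2$. By (2.2) and (2.3):

* the linear part of $\nabla_pB_{ikjl}\xi_p\xi_k\xi_l$ is $-mH_{ijk}\xi_k$;
* the linear part of $K'_{00}$ is $-2(m-1)\langle\nabla w,\xi\rangle$;
* the quadratic form in $K'_{i0}$ is trace-free.

Since $|H|^2\le5(|\nabla A|^2+|C|^2)$, we obtain

$$\begin{aligned}
\mathbb E\sum_{i,j}(K'_{ij})^2&\le6|\nabla B|^2+2m|H|^2\le6|\nabla B|^2+10m(|\nabla A|^2+|C|^2),\\
2\,\mathbb E\sum_i(K'_{i0})^2&\le4m(|\nabla A|+|C|)^2\le8m(|\nabla A|^2+|C|^2),\\
\mathbb E(K'_{00})^2&\le6|\nabla A|^2+4(m-1)^2|\nabla w|^2,\\
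\mathbb E(a')^2&\le6|\nabla A|^2+4(2m+1)|\nabla w|^2 .
\end{aligned}$$

Adding these, with weight $m-1$ on the last, gives

$$\mathbb E|\mathbf R'|^2\le6|\nabla B|^2+24m|\nabla A|^2+18m|C|^2+12m(m-1)|\nabla w|^2\le6G .\qquad∎$$

Multiply (2.4) by $6/\big(d(d+2)(d+4)\big)$ and apply Lemma 6. For $d\ge3$ we have

$$\frac{8(d-1)}{d+4}\ge2,\qquad36\Big(\frac23\Big)^{3/2}\frac{\sqrt{d(d+2)}}{d+4}\le20 .$$

The result is an inequality whose constants depend on neither $n$ nor $m$:

$$\int_{\mathcal S}|\mathbf R'|^2d\nu+2\int_Mq^2\,u^m dV\le20\int_Mq^3\,u^m dV.\tag{5.3}$$

### 5.3. Choice of the base point

We use Wiener's dominated ergodic theorem [Wi; Kr, §1.6]. For a measure-preserving flow $\varphi_t$ on a finite measure space, it states that

$$\Big\|\sup_{T>0}\frac1T\int_0^T|\psi\circ\varphi_t|\,dt\Big\|_{L^2}\le2\|\psi\|_{L^2}.$$

Apply it on $(\mathcal S,\nu)$ to the bounded function $\psi=|\mathbf R'|$, and write

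$$\mathcal M(v)=\sup_{T>0}\frac1T\int_0^T|\mathbf R'|(\varphi_tv)\,dt .$$

Then (5.3) gives

$$\int_M\Big(\frac14\int\mathcal M^2d\sigma+2q^2-20q^3\Big)u^m\,dV\le0 .$$

Since $M$ is not the hemisphere, $F\not\equiv0$, so $\{q>0\}$ is a nonempty open set. The integrand is nonnegative outside this set. Hence it is nonpositive at some $x\in M^\circ$ with $q(x)>0$. Fix this point and write $q=q(x)$. Then

$$q\ge\frac1{10},\qquad\int\mathcal M^2d\sigma\le80q^3 .$$

For directions $v$ at $x$, put

$$T=\frac1{18\sqrt q}<\frac15,\qquad h_0(v)=\big(|\mathbf R(v)|-T\mathcal M(v)\big)_+,\qquad h=\min(h_0,T^{-2}).$$

By the triangle inequality,

$$\|h_0\|_{L^2(\sigma)}\ge q-\frac{\sqrt{80}}{18}\,q\ge\frac q2 .$$

By Lemma 6, $\int h_0^4\,d\sigma\le24q^4$. Since $\min(z,1)\ge z-z^2/4$ and $q^2T^4=18^{-4}$, it follows that

$$\int h^2T^4\,d\sigma\ge\frac{1}{4\cdot18^{4}}-\frac{6}{18^{8}}\ge\frac1{5\cdot18^4}.$$

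We claim that

$$\Theta_v(t)\le1-\frac{h(v)^2T^4}{81}\qquad\text{for all }v\text{ and all }t\ge\frac\pi2 .$$

This is clear if $h(v)=0$ or $t\ge\tau(v)$. Otherwise $2T<t<\tau(v)$ and

$$h+\int_0^T|\mathbf R'|\,dt\le h_0+T\mathcal M=|\mathbf R(v)|,$$

so Lemma 3(2) applies.

The interval $[\pi/2,\pi]$ carries half the mass of $\sin^{d-1}t\,dt$, and $\Theta_v\le1$ everywhere. Therefore (5.2) gives

$$1-V_m\ge\frac12\cdot\frac1{81}\cdot\frac1{5\cdot18^4}=\frac1{85\,030\,560}>10^{-8}.$$

This proves Proposition 4. ∎

## 6. Proofs of the theorems

**Theorems A and B.** Combine Propositions 2 and 4, noting that $V_0=2\,\mathrm{Vol}(M)/\omega_n$. ∎

**Theorem C.** Here $\Delta u=-nu$, so

$$\sum_i\kappa_i|\Sigma_i|=n\int_Mu\,dV=\omega_{n-1}V_1 .$$

The second inequality is therefore Proposition 4.

For the first, we use polar coordinates in $M$ centered at a point $z$ of a boundary component with the smallest surface gravity. Let $v$ be a unit vector at $z$ with inward normal component $c>0$. Let $\tau(v)$ be the supremum of the times up to which $\gamma_v$ exists and is minimizing. By (2.1) and (2.2), Lemma 3(1) applies with

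$$k=n-1,\qquad\mu=1,\qquad f=\frac{u(\gamma_v)}{c\,\kappa_{\min}},\qquad a=-A(\gamma_v',\gamma_v').$$

By the remark at the end of §4, these geodesics reach every point of $M^\circ$. Hence

$$\int_Mu\,dV\le\kappa_{\min}\int_{\{c>0\}}c\int_0^{\tau(v)}\Theta_v(t)\sin^nt\,dt\,dv\le\kappa_{\min}\int_{\mathbb S^n_+}u_0\,dV .$$

That is, $V_1\le\kappa_{\min}$.

Suppose that equality holds. Then $\tau(v)=\pi$ and $\Theta_v\equiv1$ for almost every $v$. Let $\Omega$ be the open set of vectors $tv$ such that $c>0$, $0<t<\pi$ and $\gamma_v((0,t])\subset M^\circ$. By Lemma 3(1),

$$\exp_z^*g=dt^2+\sin^2t\,g_{\mathbb S^{n-1}}$$

almost everywhere on $\Omega$, and hence everywhere on $\Omega$. Since $\exp_z\Omega$ is dense in $M$, we get $B\equiv0$. So $M$ is the hemisphere. ∎

**Theorem D.** Define $B$ on $N$ as in §2. If $B\equiv0$, then $N$ is a spherical space form, so it is the sphere or has volume at most $\omega_d/2$.

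Otherwise $d\ge4$, and $B$ is trace-free and divergence-free. Put $F=|B|^2$ and $G=|\nabla B|^2$. The computation of (2.5), with $X=0$ and $A=0$, gives

$$\tfrac12\Delta F=G+2(d-1)F+2Q .$$

Thus (2.4) holds with the Riemannian measure in place of $u^m dV$.

Take $\mathcal S$ to be the unit tangent bundle of $N$, with $\sigma$ the uniform probability measure on each fiber. Take $\mu=0$ and $\mathbf R(v)=B(\cdot,v,\cdot,v)$. Lemma 6 holds by the same proof, with $\xi$ Gaussian in $\mathbb R^d$ and only the entries $K_{ij}=B_{ikjl}\xi_k\xi_l$ present. This gives (5.3).

Ordinary polar coordinates give (5.2) with $\mathrm{Vol}(N)/\omega_d$ in place of $V_m$. Section 5.3 now applies without change. ∎
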